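\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}[proposition]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{notation}[proposition]{Notation}
\numberwithin{equation}{section}
\newcommand{\chm}{\underline\chi}
\newcommand{\chp}{\overline\chi}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\Pol}{\mathfrak P_\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\rm top}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Intermediate entropies of real-analytic diffeomorphisms}
\author{Claude}
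\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider real-analytic diffeomorphisms of closed manifolds of any dimension. We prove that the entropies of their ergodic measures fill the interval between zero and the topological entropy. Thus Katok's intermediate entropy conjecture, which fails in class $C^\infty$, holds in the analytic category, and an analytic diffeomorphism of positive entropy is never uniquely ergodic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Horseshoes \emph{versus} zero exponents}

By the classical work of Katok \cite{Kat}, a hyperbolic ergodic measure of a $C^2$ diffeomorphism is approximated in entropy by horseshoes. On a surface every ergodic measure of positive entropy is hyperbolic, so every nonnegative number below the topological entropy is the entropy of an ergodic measure. Katok conjectured that this holds in all dimensions. A related problem, recorded in \cite[p.~141]{Kat}, is Herman's question whether a diffeomorphism of positive entropy can be minimal or strictly ergodic.

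Once zero exponents appear, there may be no horseshoes. Herman \cite{Her} found a minimal analytic diffeomorphism of positive entropy, and there are strictly ergodic homeomorphisms of positive entropy on manifolds \cite{BCL}. The conjecture has been verified when some additional structure replaces hyperbolicity. This includes skew products with hyperbolic fibers \cite{Sun10}, weak forms of specification \cite{QS,Bur,Sun25}, certain homogeneous systems \cite{GSW}, and certain partially hyperbolic systems with one-dimensional center \cite{YZ}.

Recently, Lin and Tian \cite{LT} disproved the conjecture in class $C^\infty$, on every closed manifold of dimension at least three. They couple a horseshoe to a center drift that vanishes exactly on a prescribed subshift. This requires smooth functions with arbitrary zero sets, and leaves the analytic case open. Here we settle that case, with no assumption on the exponents.

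\subsection{Entropies and conditional measures}

Let $f$ be a real-analytic diffeomorphism of a closed real-analytic manifold $M$. We write $h(\mu)$ for the entropy of an invariant probability measure and put
\[
\mathcal H(f)=\{h(\mu)\colon \mu \text{ ergodic}\}.
\]
An ergodic measure has a splitting $E^s\oplus E^c\oplus E^u$ according to the signs of its exponents. Its conditional measures on stable and unstable manifolds may live on proper submanifolds. We denote by $Z^s(x)$ and $Z^u(x)$ the smallest analytic submanifolds carrying them, and by $T^s$ and $T^u$ the tangent spaces of these at $x$ (see Section~\ref{ss.zariski}).

\subsection{Main results}

\begin{mainthm}\label{A}
Every real-analytic diffeomorphism $f$ of a closed manifold satisfies $\mathcal H(f)=[0,\htop(f)]$.
\end{mainthm}

The intermediate values already occur near any given ergodic measure.

\begin{mainthm}\label{B}
Let $\mu$ be an ergodic measure of a real-analytic diffeomorphism of a closed manifold, and let $0\le h_0<h(\mu)$. Then $\mu$ is a weak$^*$ limit of ergodic measures of entropy exactly $h_0$.
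\end{mainthm}

In particular, the strictly ergodic part of Herman's question has a negative answer in the class to which his minimal example belongs.

\begin{maincor}\label{C}
A uniquely ergodic real-analytic diffeomorphism of a closed manifold has zero topological entropy.
\end{maincor}

The proofs rest on the following structure theorem.

\begin{mainthm}\label{D}
Let $\mu$ be an ergodic measure of positive entropy of a real-analytic diffeomorphism of a closed manifold. There is a measurable invariant family of germs of analytic submanifolds $\Sigma(x)\ni x$ such that, for almost every $x$:
\begin{enumerate}
\item $\Sigma(x)$ contains $Z^s(x)$ and $Z^u(x)$ near $x$, and its germ at a typical nearby point $y$ of either of them is $\Sigma(y)$;
\item $T_x\Sigma(x)=T^s\oplus V^c\oplus T^u$, where $V^c\subset E^c$ is spanned by the curvature of $E^s\oplus E^u$ along the conditional measures, in the sense of Proposition~\ref{p.curv}.
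\end{enumerate}
\end{mainthm}

\begin{remark}[Related results]
An analytic obstruction to a drift as in \cite{LT} is visible in a theorem of Gao and Shen \cite{GS}. Over an analytic expanding circle map, the maximizing measures of an analytic function have zero entropy unless the function is cohomologous to a constant. In dimension three, dichotomies between joint integrability and quantitative non-integrability were obtained by Tsujii and Zhang \cite{TZ} and by Eskin, Potrie and Zhang \cite{EPZ}. Theorem~\ref{D} is an analytic statement of this kind in any dimension.
\end{remark}

\subsection{Further remarks}

We lower the entropy by concatenating typical orbit segments in a restricted way. Each concatenation leaves an error in the center direction, and this error does not decay. By Theorem~\ref{D} it can be confined to $\Sigma$, where non-integrability allows us to correct it.

A correction moves the orbit to a new typical point, whose future could be worse than that of the old one. We therefore work with a value function, and show that almost every error can be corrected without loss of value (Proposition~\ref{p.steer}).

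Several ingredients come from earlier work. Zariski closures of conditional measures in normal form coordinates are used in measure rigidity \cite{BEFR}. Lemma~\ref{l.lift} is a form of Ledrappier's invariance principle \cite{Led}. The approximate independence of past and future is used as in \cite{BPS}. Section~\ref{s.conv} is in the spirit of the Hartogs theory of separate analyticity. Section~\ref{s.osc} adapts Dolgopyat's method \cite{Dol}, in the form of \cite{DJ,BLT}, to measures that are regular only at most scales. Ergodic measures built by infinitely many corrections of decreasing size appear in \cite{GIKN}.

Section~\ref{s.prel} collects facts on conditional measures. Theorem~\ref{D} is proved in Sections~\ref{s.formal} and~\ref{s.conv}. Sections~\ref{s.osc} and~\ref{s.steer} provide the corrections, and Section~\ref{s.end} proves Theorems~\ref{A} and~\ref{B}.

\begin{notation}
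From now on $\mu$ is ergodic and $h=h(\mu)>0$. Null sets are discarded without comment. Every statement on unstable objects has a stable counterpart.

A \emph{Lusin set} is a compact set, of measure as close to one as we wish, on which the measurable objects under discussion are continuous and the almost everywhere limits under discussion are uniform. These limits include the frequencies of visits to sets chosen earlier.
\end{notation}

\section{Preliminaries}\label{s.prel}

\subsection{Charts, partitions, and names}

Fix $0<\chm<\chp$ such that the moduli of the nonzero exponents lie strictly between them. We use $\eps$-Lyapunov charts \cite{BP}, also in the complex domain.

A measurable invariant family of analytic germs (of submanifolds, subbundles or forms) has tempered size along orbits. Indeed, the germ at time $t$ is the image of the germ at a visit to a Lusin set at time $t+o(t)$. Such families can therefore be built into the charts.

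Let $\xi^u$ be an increasing partition subordinate to the unstable manifolds, as in \cite{LY}, and let $\xi^s$ be its stable counterpart. Put $\xi^u_t=f^{-t}\xi^u$ and $\xi^s_t=f^t\xi^s$. Their atoms have diameter at most $e^{-\chm t}$, and $H(\xi^u_1\mid\xi^u)=h$ by \cite[Corollary~5.3]{LY}.

For a partition $\cP$, the atoms of $\cP_a^b=\bigvee_{a\le t\le b}f^{-t}\cP$ are called \emph{names on $[a,b]$}. A partition of finite entropy is \emph{adapted} to a Lusin set $K$ if:
\begin{itemize}
\item $\xi^*\vee\cP$ refines $\xi^*_1$ for $*=s,u$;
\item two points with the same name on an interval containing a visit to $K$ stay, during that interval, at a distance much smaller than the size of the charts.
\end{itemize}
Adapted partitions of arbitrarily small diameter exist, by the finiteness of $H(\xi^*_1\mid\xi^*)$ and Ma\~n\'e's lemma \cite{Man}. We write $I(\cdot\mid\cdot)$ for conditional information.

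\begin{lemma}\label{l.info}
Let $\cP$ be adapted and $L>1$. Then $I(\cP_{-Ln}^{n}\mid\xi^u_n)=o(n)$ almost everywhere. If $\mathcal C_n$ are measurable partitions with $I(\mathcal C_n\mid\xi^u_n)=o(n)$ almost everywhere, then almost everywhere
\[
I(\cP_n^{Ln}\mid\mathcal C_n)=(L-1)hn+o(n).
\]
\end{lemma}

\begin{proof}
Let $q_n$ be a sub-probability vector on names that depends only on the conditioning. By Markov's inequality and Borel--Cantelli, the conditional information of the name is at most $-\log q_n+o(n)$.

For the first assertion, let $q_n$ be the product over $t$ of the conditional probabilities of the symbol at time $t$ given $\xi^u_{\min(t+k,n)}$. The ergodic theorem gives the bound $(L+1)nH(\cP\mid\xi^u_k)+o(n)$, and $H(\cP\mid\xi^u_k)\to0$.

Markov approximations of increasing order give the upper bound in the second assertion. For the lower bound,
\[
(L-1)hn+o(n)=I(\xi^u_{Ln}\mid\xi^u_n)\le I(\mathcal C_n\mid\xi^u_n)+I(\cP_n^{Ln}\mid\mathcal C_n\vee\xi^u_n).
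\]
By the first paragraph, the last term is at most $I(\cP_n^{Ln}\mid\mathcal C_n)+o(n)$.
\end{proof}

Azuma's inequality, applied in each residue class modulo $L$, gives the following.

\begin{lemma}\label{l.tree}
Let $B_t$ be a union of atoms of $\xi^u_{t+L}$ with $\mu(B_t\mid\xi^u_t)\le p$. In an atom of $\xi^u_n$, the points lying in $B_t$ for more than $2pm$ values $t\in[n,n+m)$ have conditional measure at most $Ce^{-cm}$. Here $C,c>0$ depend only on $p$ and $L$.
\end{lemma}

\subsection{Zariski closures of conditional measures}\label{ss.zariski}

By \cite{KS}, there are measurable coordinates $W^u(x)\to E^u_x$ in which $f$, and the transitions between points of one leaf, are sub-resonance polynomial maps. They are analytic, because the limit defining them converges on a complex ball (compare \cite{BDM}). Thus each leaf carries finite-dimensional spaces $\Pol$ of polynomials of weighted degree at most $\omega$, and $f$ preserves these spaces.

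Let $Z^u(x)$ be the Zariski closure of the conditional measure on $\xi^u(x)$. Suprema over an atom are taken over the support of its measure.

\begin{lemma}\label{l.nc}
The variety $Z^u(x)$ is unchanged if $\xi^u$ is replaced by $\xi^u_t$, and it is smooth at $x$. Given $\omega$, there is a Lusin set $K$ such that for every $p>0$ there are $\eta,L>0$ with the following property. If $Q\in\xi^u_t$ meets $f^{-t}K$ and $g\in\Pol$ is not zero on $Q$, then the atoms of $\xi^u_{t+L}$ meeting $\{|g|\le\eta\sup_Q|g|\}$ have conditional measure at most $p$ in $Q$.
\end{lemma}

\begin{proof}
The space of elements of $\Pol$ vanishing on $\xi^u_t(x)$ increases with $t$. Its dimension is a stationary process, so the space is constant.

Let $p(x)$ be the largest measure in $\xi^u(x)$ of the zero set of a nonzero element of $\Pol|_{Z^u(x)}$. The maximum is attained, so $p(x)<1$. At a density point $y$ of such a zero set we would have $p(f^ty)\to1$, against recurrence. Hence proper subvarieties, and in particular the singular locus, are null.

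The last assertion follows from compactness of the unit sphere of $\Pol|_{Z^u(x)}$ and Egorov's theorem.
\end{proof}

Let $B(x,r)$, $r\le1$, be the balls of normalized Lyapunov charts on the complexification of $Z^u(x)$, so that
\[
B(f^{-1}x,e^{-\chp}r)\subset f^{-1}B(x,r)\subset B(f^{-1}x,e^{-\chm}r).
\]
Put $U_t(y)=f^{-t}B(f^ty,1)$.

The cocycle on $\Pol|_{Z^u}$ is a subquotient of a cocycle of jets, so it has Lyapunov norms. Modulo constants its exponents are less than $-\chm$. The sup norms over $\xi^u_t(y)$ and over $U_t(y)$ agree with the Lyapunov norm at $f^ty$ up to factors $e^{o(t)}$. Indeed, both are monotone in $t$, and all three are comparable at visits to a Lusin set.

\begin{lemma}\label{l.loj}
Given $A,r>0$, there are a Lusin set $G$ and $c>0$ such that the following holds for large $n$. Let $Q\in\xi^u_n$, and let $g$ be holomorphic, real on real points, and bounded by one in the $r$-neighborhood of $Q$. Then either $|g|\le e^{-An}$ on $U_n(y)$ for all $y\in Q\cap G$, or
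\[
\mu\big(G\cap\{|g|\le e^{-3An}\}\mid Q\big)\le e^{-cn}.
\]
In particular, proper analytic subsets of $Z^u(x)$ are null.
\end{lemma}

\begin{proof}
On $Q$ and on the sets $U_n(y)$, the function $g$ is within $e^{-4An}$ of a Taylor polynomial $\tilde g\in\Pol$, where $\omega=\omega(A)$. If the first alternative fails, then $\sup_Q|\tilde g|\ge e^{-An-o(n)}$. So for some $\tau=\tau(A)>0$ we have $\sup_{\xi^u_t(y)}|\tilde g|\ge e^{-2An}$ for all $y\in Q\cap G$ and $n\le t\le(1+\tau)n$.

Take $K$ and $L$ from Lemma~\ref{l.nc} with $p=1/8$. Consider the atoms of $\xi^u_t$ that meet $f^{-t}K$ and satisfy this lower bound. Inside them, let $B_t$ consist of the atoms of $\xi^u_{t+L}$ meeting $\{|\tilde g|\le 2e^{-3An}\}$. A point $y\in G$ with $|g(y)|\le e^{-3An}$ lies in $B_t$ whenever $f^ty\in K$. Lemma~\ref{l.tree} gives the second alternative.

At a typical density point $y$ of $\{g=0\}$, the first alternative holds for every $A$. Hence $g|_{Z^u}$ is flat at $y$, and so it vanishes near $y$.
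\end{proof}

\begin{lemma}\label{l.np}
For almost every $x$, the conditional measure vanishes on pluripolar subsets of the complexification of $Z^u(x)$.
\end{lemma}

\begin{proof}
Let $\Psi\not\equiv-\infty$ be plurisubharmonic on a connected open set containing a typical point $y$. For large $t$ put
\[
M_t=\sup_{U_t(y)}\Psi,\qquad m_t=M_t-\sup_{B(f^ty,e^{-\chm})}\Psi\circ f^{-t}.
\]
Then $M_t\downarrow\Psi(y)$ and $m_t\le M_t-M_{t+1}$. Convexity in the logarithm of the radius gives $M_t-M_{t+k}\le(\chp/\chm)km_t$. Put $\gamma=\chm/(8\chp)$, and call $t$ \emph{good} if $M_t-M_{t+2L}\le\gamma Lm_t$.

We claim that, for large $L$, the good times of almost every $y$ have lower density greater than $3/4$. Cut a Lusin set $K$ into small pieces. Consider the points $f^ty$ lying in one piece and one atom of $\xi^u$. There are concentric balls $B'\Subset B''$ lying between $B(f^ty,e^{-\chm})$ and $B(f^ty,1)$ for all of them. Normalize $\Psi\circ f^{-t}$ to have supremum $0$ on $B''$ and $-1$ on $B'$. The normalized functions form a compact family.

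If $t$ is not good, the normalized function is at most $1-\gamma L$ on $B(f^ty,e^{-2\chp L})$. By convexity, as $L\to\infty$ such points accumulate only where a limit function has Lelong number at least $\gamma/(4\chp)$. By Siu's theorem \cite{Siu} this set is a proper analytic set, hence null by Lemma~\ref{l.loj}. By compactness and Egorov's theorem, for large $L$ a fixed neighborhood of these points has uniformly small measure. Lemma~\ref{l.tree} and Borel--Cantelli prove the claim.

Let $D_j=M_{jL}-M_{(j+1)L}$. Some $t$ in the $j$th block has $m_t\le D_j/L$, so $D_{j+1}\le2(\chp/\chm)D_j$. If more than half of the times in the block are good, then some good $t$ has $m_t\le2D_j/L$, so $D_{j+1}\le2\gamma D_j$. This happens for more than half of the blocks. Hence $D_j$ decays exponentially and $\Psi(y)>-\infty$.
\end{proof}

\subsection{Lifts}

Suppose that $f$ acts analytically on an analytic vector bundle over $M$, and that $F$ is a measurable invariant subbundle. Then $f$ induces an analytic diffeomorphism of the Grassmann bundle, and $x\mapsto F(x)$ carries $\mu$ to an isomorphic measure. A \emph{lift} is the result of finitely many such steps, and we say that it \emph{records} the subbundles used. We keep the letters $f,\mu,x$ on lifts.

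The \emph{Oseledets lift} $M'$ records all Oseledets spaces of $TM$. Its fiber exponents are differences of distinct exponents, so $M'$ and $M$ have the same center space. Jets of invariant formal submanifolds are iterated tangent spaces, so they are also recorded by lifts.

\begin{lemma}\label{l.lift}
Let $\widehat M$ be a lift of $M$. Typical points on one unstable manifold of $M$ lie on one unstable manifold of $\widehat M$. The projection $Z^u(\widehat M)\to Z^u(M)$ is a submersion at almost every point.
\end{lemma}

\begin{proof}
It suffices to treat an invariant subbundle $F$ of one Oseledets space $E_\chi$. Oseledets spaces are H\"older on large compact sets \cite{ABF}, so they approach each other exponentially along backward orbits in one leaf. Since $E_\chi$ has a single exponent, it has invariant unstable holonomies. Use them to regard $F$, on each atom of $\xi^u$, as a map to one Grassmannian.

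Let $J$ be the mutual information of $F$ and $\xi^u_1$ given $\xi^u$. Discretize $F$ at scale $e^{-\eps n}$. The result has conditional entropy $O(\eps n)$, and its mesh still tends to zero after $t\le n$ iterates. By the chain rule and lower semicontinuity of mutual information, its mutual information with $\xi^u_n$ given $\xi^u$ is at least $n(J-o(1))$. Hence $J=0$. So $F$ is conditionally independent of every $\xi^u_n$, and is therefore constant on atoms. This proves the first assertion.

It follows that the conditional measures of $M$ and $\widehat M$ are locally proportional. By Lemma~\ref{l.loj}, $Z^u(\widehat M)$ projects into $Z^u(M)$ and the projection has its maximal rank almost everywhere. If that rank were less than $\dim Z^u(M)$, a proper submanifold would have positive measure.
\end{proof}

\section{The formal manifolds $\Sigma(x)$}\label{s.formal}

Fix a countable directed family of lifts with the following property. With each member it contains the Oseledets lift, and lifts recording $T^s$, $T^u$ and each finite jet of the formal center-stable and center-unstable manifolds. In this section and the next, $M$ denotes any member.

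\subsection{Derivations}

Let $\cA$ be the algebra of measurable functions which, on each of countably many measurable pieces, are analytic functions of the position in some lift of the family.

An \emph{unstable field} is a compatible choice of vectors in the spaces $T^u$ of all these lifts, with coordinates in $\cA$. By Lemma~\ref{l.lift}, such fields span $T^u$ in every lift. They act on $\cA$ by the chain rule. This action is well defined: by Lemma~\ref{l.loj}, if an analytic function vanishes on a set of positive measure, then its derivative along $T^u$ vanishes almost everywhere on that set.

Let $\cD$ be the smallest $\cA$-module of derivations that contains the stable and unstable fields and is closed under brackets and countable gluing. Its elements obey the chain rule, so each $D\in\cD$ determines a measurable vector field $D^M$ on $M$. These vectors span an invariant subbundle $V=V(M)$.

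On a piece, choose coordinates $(z,u)$ in which $V$ is a graph over the $z$-space, and choose $D_i\in\cD$ with $D_iz_j=\delta_{ij}$. Call $\varphi\in\cA$ \emph{basic} if $D\varphi=0$ whenever $D^M=0$. Coordinates are basic.

If $D^M=0$, then $[D,D_i]$ kills $z$, so $[D,D_i]^M=0$. In the same way $[D_i,D_j]^M=0$. Hence the $D_i$ preserve basic functions and commute on them. Each basic $\varphi$ thus has a formal Taylor series $\sum_\alpha D^\alpha\varphi(x)z^\alpha/\alpha!$.

The graph of the series of $u$ is a formal submanifold $\Sigma(x)$ tangent to $V$. By the chain rule it is independent of the coordinates, and the family is invariant. Passing to Taylor series commutes with derivatives and with analytic functions. This gives the following principle.
\begin{enumerate}
\item[$(*)$] An analytic equation on finite jets of $\Sigma(x)$ that holds at $x$ for almost every $x$ holds identically on $\Sigma(x)$.
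\end{enumerate}

\begin{lemma}\label{l.jets}
Each finite jet of $\Sigma$ extends holomorphically to the complex local manifold $Z^u(x)$. The extension equals the jet of $\Sigma(y)$ at almost every $y$. Its Taylor series at $x$ is obtained by restricting the jets of $\Sigma(x)$ to $Z^u(x)$.
\end{lemma}

\begin{proof}
For a basic $\varphi$ and an unstable field $X$ we have $X\varphi=\sum(Xz_i)D_i\varphi$. On the piece containing $x$, represent $\varphi$ and the $D_i\varphi$ by analytic functions $g$ and $g_i$ on a lift $\widehat M$. By Lemma~\ref{l.loj}, $dg=\sum g_i\,dz_i$ on $Z^u(\widehat M)$ near $x$. So $g$ descends to a germ on $Z^u(M)$, and by induction this germ has the stated Taylor series.

The resulting germs of jets form an invariant family. Pushing them forward from a remote past visit to a Lusin set extends them to the whole local manifold. Finally, if $x,y$ are independent points of one atom of $\xi^u$, then $f^{-t}x$ and $f^{-t}y$ lie in the same piece with probability tending to one. This gives the equality at almost every $y$.
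\end{proof}

\subsection{Brackets create no new hyperbolic directions}

\begin{proposition}\label{p.nh}
We have $V=T^s\oplus V^c\oplus T^u$, where $V^c=V\cap E^c$.
\end{proposition}

\begin{proof}
Since $V$ is invariant, it suffices to show that its projection $\pi^uV$ to $E^u$ lies in $T^u$.

Let $\psi_x$ be an analytic submersion on $W^u(x)$, near $x$, with zero set $Z^u(x)$. For $y$ near $x$ in the lift recording center-stable $N$-jets, let $W_N(y)$ be the polynomial graph with that jet, and put
\[
G_{x,N}(y)=\psi_x\big(W_N(y)\cap W^u(x)\big).
\]
At $x$ we have $dG_{x,N}=d\psi_x\circ\pi^u$. For $N'>N$, the difference $G_{x,N'}-G_{x,N}$ vanishes to order $N+1$ on the fiber over $x$.

It is enough to prove that $D_1\cdots D_kG_{x,N}(x)=0$ for every word in stable and unstable fields, acting on the variable $y$. This value does not depend on $N\ge k$. After inserting identity operators, we may assume that $k=2l+1$ and that each $D_i$ is the identity or a field of type $*_i\in\{s,u\}$, where $*_1\cdots*_{2l}$ is a palindrome and $*_k=u$. Suppose that the value is bounded away from zero on a set $S$ of positive measure. We shrink $S$ so that it lies in one piece for each of the finitely many functions below.

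\smallskip\noindent\textbf{Constants.}
Put $A_0=1$. Given $A_{i-1}$, choose $N_i$ with $\chm(N_i-k)>A_{i-1}+1$. Let $\Lambda_i$ bound the exponents of a lift on which $D_{i+1}\cdots D_kG_{x,N_i}$ is defined, and put $A_i=3(A_{i-1}+\Lambda_i+2)$. Finally choose $N\ge\max N_i$ with $\chm N>A_k+1$, and put $g_i=D_{i+1}\cdots D_kG_{x,N}$. Here $\chm$ refers to $M$. The partitions $\xi^s,\xi^u$ are taken in a lift on which all the $g_i$ are defined.

\smallskip\noindent\textbf{A random path.}
Let $y_0$ have law $\mu$, and draw $y_i$ from the conditional measure on $\xi^{*_i}_n(y_{i-1})$. Call the resulting law $\mathbb P$, and set $x=y_0$. Let $E_i$ be the event that:
\begin{itemize}
\item $y_0\in S$;
\item $y_0,\dots,y_i$ lie in a fixed Lusin set, belong to the same piece, and are $Ce^{-\chm n}$-close in $M$;
\item $|g_i(y_i)|\le e^{-A_in}$.
\end{itemize}
We claim that $\mathbb P(E_k)\ge e^{-o(n)}$.

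Draw one more point $w$ from $\xi^u_n(y_0)$. Given $y_l$, the halves $(y_{l-1},\dots,y_0,w)$ and $(y_{l+1},\dots,y_k)$ are independent and have the same law. Let $Q$ denote the name on $[0,Nn]$ for an adapted partition. Let $\mathbb P'$ be the coupling in which the two halves keep their laws, satisfy $Q(w)=Q(y_k)$, and are independent given $y_l$ and this name.

On the variables $y_0,\dots,y_k$, the relative entropy of $\mathbb P'$ with respect to $\mathbb P$ equals
\[
H(Q(w)\mid y_l)-H(Q\mid\xi^u_n).
\]
The second term is at least $(N-1)hn$. Consecutive points of the path have the same symbol at time $t\in[0,n]$ with probability tending to one as $n-t\to\infty$. So the name of $w$ on $[0,n]$ has entropy $o(n)$ given that of $y_l$, and the first term is at most $(N-1)hn+o(n)$. The relative entropy is therefore $o(n)$.

For small $\eps$, the charts carry locally invariant $C^{N+1}$ center-stable manifolds. Under $\mathbb P'$ the point $w\in Z^u(x)$ follows $y_k$ for $Nn$ steps. Outside an event of small probability it is thus within $Ce^{-\chm Nn}$ of $W_N(y_k)$, and so $|g_k(y_k)|\le e^{-A_kn}$. Hence $\mathbb P'(E_k)\ge\mu(S)/2$. With the bound on the relative entropy, this proves the claim.

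\smallskip\noindent\textbf{Descent.}
Suppose that $\mathbb P(E_i)\ge e^{-o(n)}$. Apply Lemma~\ref{l.loj} to the $i$th step, with $A=A_i/3$. The second alternative contributes probability at most $e^{-cn}$. So, with probability $e^{-o(n)}$, the first two conditions of $E_{i-1}$ hold and $|g_i|\le e^{-A_in/3}$ on $U_n(y_{i-1})$. If $D_i$ is the identity, this gives $E_{i-1}$.

Otherwise split the vector $D_i(y_{i-1})$ as $X+X'$, where $X$ has exponents of modulus at most $\Lambda_i$ and $X'$ has larger ones. Cauchy's estimate gives
\[
|dg_i(X)|\le e^{(\Lambda_i+1-A_i/3)n}.
\]
The vector $X'$ projects to zero in the lift that defines $\Lambda_i$. It therefore acts only on the part of $g_i$ coming from $G_{x,N}-G_{x,N_i}$, and $|dg_i(X')|\le Ce^{-\chm(N_i-k)n}$. Again $E_{i-1}$ holds.

Thus $\mathbb P(E_0)>0$ for all large $n$, which contradicts the choice of $S$.
\end{proof}

\subsection{Curvature}\label{ss.curv}

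Let $M'$ be the Oseledets lift of $M$, and $M''$ that of $M'$. Near typical points of $M'$, the tautological splitting of $TM$ defines an analytic projection $\pi^c$ onto $E^c$. Let $\theta$ be the $E^c$-valued $1$-form on $M'$ obtained by projecting to $TM$ and applying $\pi^c$. Its curvature is
\[
\beta(X,Y)=-\theta([X,Y]),\qquad X,Y\in\ker\theta.
\]
In the same way $M''$ carries analytic $1$-forms $\pi_\chi$ with values in the tautological spaces $E_\chi\subset TM'$. All these objects are invariant under $f$.

Restrict them to the formal manifold $\Sigma=\Sigma(x)$ of $M''$. By $(*)$, the bundles below have constant rank, and $\theta\circ\pi_\chi=0$ for $\chi\neq0$. Put $V^c=\theta(T\Sigma)$ and
\begin{gather*}
\Omega(X,Y)=\sum_{\chi>0}\big(\beta(\pi_{-\chi}X,\pi_\chi Y)-\beta(\pi_{-\chi}Y,\pi_\chi X)\big),\\
V_\lambda=\sum_{0<\chi<\lambda}\operatorname{span}\beta(\pi_{-\chi}T\Sigma,\pi_\chi T\Sigma)\subset V^c,
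\qquad \theta_\lambda=\theta \bmod V_\lambda .
\end{gather*}

\begin{proposition}\label{p.curv}
On $\Sigma$, the restriction of $d\theta_\lambda$ to $\ker\theta_\lambda$ equals $\Omega\bmod V_\lambda$. Moreover $V_\lambda=V^c$ for large $\lambda$. In other words, $V^c$ is spanned by $\beta(T^s(M'),T^u(M'))$.
\end{proposition}

\begin{proof}
At $x$, the space $\ker\theta_\lambda$ is the sum of the hyperbolic part $\ker\theta$ and a central copy of $V_\lambda$. On it, $d\theta_\lambda$ is an invariant tensor with values in a bundle with zero exponents. So it pairs only opposite exponents. This proves the identity at $x$ when one of the two vectors lies in $\ker\theta$. By $(*)$, this case holds on all of $\Sigma$.

Let $X,Y$ be sections of $\ker\theta$ killed by all $\pi_\chi$ with $|\chi|\ge\lambda$. By the case just proved, bracketing with $X$ or $Y$ preserves $\ker\theta_\lambda$. By the Jacobi identity, so does bracketing with $[X,Y]$. The vectors $\theta([X,Y])$ span $V_\lambda$ at $x$. Hence $d\theta_\lambda$ vanishes on pairs of central vectors of $\ker\theta_\lambda$, as does $\Omega$. Another use of $(*)$ gives the identity.

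For large $\lambda$, the identity says that $\ker\theta_\lambda$ is involutive. The derivations $D$ with $D^{M''}\in\ker\theta_\lambda$ are then closed under brackets. They include all stable and unstable fields, so $\theta_\lambda=0$. The last sentence follows from Proposition~\ref{p.nh} for $M'$.
\end{proof}

\section{Convergence: proof of Theorem~\ref{D}}\label{s.conv}

\begin{proposition}\label{p.conv}
For almost every $x$ the formal manifold $\Sigma(x)$ converges.
\end{proposition}

\begin{proof}
Let $\widehat M$ record the Oseledets splitting, $T^s$ and $T^u$, and put $W=T^s\oplus T^u$. Take a subset $K$ of a Lusin set, of positive measure, with tiny diameter and large return times. Choose coordinates $(p,q,u)$ on $M$ in which, near $K$, the space $W$ is a graph over $p$ and $V$ is a graph over $(p,q)$.

For $x\in K$, let $B^u_{1/2}(x)\subset B^u_1(x)$ be the parts of the complex local manifold $Z^u(\widehat M)$ through $x$ that lie over two fixed small concentric polydiscs. Define $B^s_{1/2}(x)$ in the same way.

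By Lemma~\ref{l.jets}, $\Sigma(y)$ is defined for complex $y\in B^u_1(x)$. Let $W(y)$ project to the graph $q=L_yp$. Write the height of $\Sigma(y)$ above the point $(p(y)+p,\ q(y)+L_yp+q)$ as
\[
u(y)+\sum_{m\ge1}u_{y,m}(p,q),
\]
where $u_{y,m}$ is homogeneous of degree $m$ when $p$ has weight $1$ and $q$ has weight $2$. With sup norms on the unit polydisc, the function
\[
\ell_T(y)=\max\Big(0,\ \max_{3\le m\le T}\frac{\log\|u_{y,m}\|}{m-2}\Big)
\]
is plurisubharmonic. Divergence is an invariant property. So we may suppose, for a contradiction, that $\ell_T(x)\to\infty$ on $K$.

\smallskip\noindent\textbf{The radius is nearly constant along leaves.}
Let $F=f^\tau$ be the first return map to $K$. Then $f^{-\tau}$ maps $B^u_1(Fx)$ into $B^u_{1/2}(x)$. On the image,
\begin{equation}\label{e.ell}
\ell_T\circ f^\tau\le\ell_T+C\tau,
\end{equation}
with $C$ independent of $T$.

To see this, use the above coordinates at $y$ and $f^\tau y$, subtract the linear part of $u$, and divide $(p,q,u)$ by $(r,r^2,r^2)$, where $r=e^{-\ell_T(y)}$. The graph truncated at degree $T$ becomes bounded on a fixed polydisc. Since $f^\tau$ preserves $W$, the rescaled map and its inverse are bounded by $e^{C\tau}$ on polydiscs of radius $e^{-C\tau}$, uniformly in $r\le1$. The image is therefore a graph with bounds of the same form. It agrees with $\Sigma(f^\tau y)$ up to weighted degree $T$, and Cauchy's estimates give \eqref{e.ell}.

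Let $a(x)$ and $b(x)$ be the suprema of $\ell_T$ on $B^u_1(x)$ and $B^u_{1/2}(x)$. Then $0\le a-b\le a-a\circ F+C\tau$. A measurable coboundary with an integrable lower bound has integral zero. So Kac's lemma gives $\int_K(a-b)\,d\mu\le C$.

On a fixed plaque $B^u_1(x)$, consider the plurisubharmonic functions with supremum $0$ whose supremum on $B^u_{1/2}(x)$ is at least $-C'$. They form a compact family. The conditional measure of $\{\Psi<-s\}$ tends to zero as $s\to\infty$, uniformly on this family. Otherwise a suitable sum $\sum2^{-j}\Psi_j$ would contradict Lemma~\ref{l.np}.

Hence there is $C$ such that, for every $T$, we have $a(x)\le\ell_T(x)+C$ on nine tenths of $K$. The same holds for stable leaves. We may thus fix a typical $x\in K$ and a sequence $T\to\infty$ along which
\begin{equation}\label{e.sup}
\ell_T\le\ell_T(x)+C\quad\text{on }B^u_{1/2}(x)\cup B^s_{1/2}(x).
\end{equation}

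\smallskip\noindent\textbf{A limit function.}
After an affine change of coordinates, $x$ is the origin, $L_x=0$ and $V(x)=\{u=0\}$. Put $r=e^{-\ell_T(x)}\to0$, and let $m=m(T)\to\infty$ attain the maximum defining $\ell_T(x)$. The functions
\[
\Psi_T=\tfrac1m\log|r^{m-2}u_{x,m}|
\]
have supremum zero on the unit polydisc and satisfy $\Psi_T(sp,s^2q)=\Psi_T(p,q)+\log|s|$. A subsequence converges to a plurisubharmonic $\Psi\not\equiv-\infty$ with the same homogeneity. We show that $\Psi$ is constant, which is absurd.

Let $y(t)$ be a holomorphic curve in $B^u_{1/2}(x)$ or $B^s_{1/2}(x)$ with $y(0)=x$. Expand
\[
p(y(t))=tX+O(t^2),\quad q(y(t))=t^2Y+O(t^3),\quad L_{y(t)}=tB+O(t^2),
\]
and put $\phi_t(p,q)=(p+tX,\ q+tBp+t^2Y)$. Give $t$ weight $1$.

Fix $R$. By \eqref{e.sup} there is $c>0$, independent of $R$, such that
\[
J(t,p,q)=u(y(t))+\sum_{j\le T}u_{y(t),j}(p,q)
\]
is $O_R(r^2)$ for $|t|\le Rr$, $|p|\le cr$ and $|q|\le c^2r^2$. Define $(p',q')$ by
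\[
\phi_t(p',q')=\big(p(y(t))+p,\ q(y(t))+L_{y(t)}p+q\big).
\]
Then $p=p'+O(t^2)$ and $q=q'+O(t^3)+O(t^2)p'$. This substitution preserves weighted orders, and it is negligible at the scales above as $r\to0$.

By Lemma~\ref{l.jets}, the part of $J$ of weighted degree $m$ in $(t,p',q')$ is $u_{x,m}(\phi_t(p',q'))$. Cauchy's estimate now gives $\Psi_T\circ\phi_t\le O_R(1)/m$ for $|t|\le R$, on a polydisc independent of $R$. So $\Psi\circ\phi_t\le0$ on this polydisc for all $t\in\mathbb C$.

By homogeneity, the subharmonic function $t\mapsto\Psi(\phi_t(p,q))$ is bounded above for every $(p,q)$. It is therefore constant, and $\Psi\circ\phi_t=\Psi$.

\smallskip\noindent\textbf{Commutators.}
Take a stable curve with data $(X,B)$ and an unstable curve with data $(X',B')$. The commutators of the corresponding maps $\phi$ are the translations of $q$ by multiples of $BX'-B'X$.

Differentiating $\pi^c|_W=0$ along the first curve gives
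\[
(d\pi^c)X'=-\pi^c\big(0,\ BX',\ d^2u(X,X')\big).
\]
Antisymmetrizing, we see that $\pi^c(0,BX'-B'X,0)$ is, up to sign, the value of $\beta$ on the tangent vectors of the two curves. These values span $V^c$, by Proposition~\ref{p.curv} and Lemma~\ref{l.lift}. So $\Psi$ does not depend on $q$. The vectors $X,X'$ span the $p$-space, so $\Psi$ is constant.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{D}]
Along $Z^u(x)$, the jets of the convergent manifold $\Sigma(x)$ have the same Taylor series as the extensions in Lemma~\ref{l.jets}. They therefore coincide near $x$, which gives (1). Item (2) is contained in Propositions~\ref{p.nh} and~\ref{p.curv}.
\end{proof}

\begin{remark}[Plaques]\label{r.plaque}
Cut a Lusin set $K$ into finitely many tiny pieces. On each piece, the manifolds $\Sigma(y)$ are analytic graphs over one fixed ball. We call this graph, together with the piece, the \emph{plaque} of $y$. By Theorem~\ref{D}(1), for large $n$ the plaque is constant on the intersection of a piece with an atom of $\xi^s_n$ or $\xi^u_n$.
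\end{remark}

\section{An oscillatory estimate}\label{s.osc}

\begin{proposition}\label{p.osc}
There is $c_*>0$ such that, for every $r>0$, there are Lusin sets $G$ with the following property for large $N$. Let $S$ and $S'$ be subsets of $G$ lying in an atom of $\xi^s$ and an atom of $\xi^u$, respectively. Let $\Phi$ be holomorphic, real on real points, and bounded by $e^N$ in the $r$-neighborhood of $S\times S'$. Assume that at every point of $S\times S'$ its mixed second derivative on $T^s\times T^u$ has norm at least $e^{N/2}$. Then, for the conditional measures on the two atoms,
\[
\Big|\int_S\int_{S'}e^{i\Phi(v,w)}F(v)F'(w)\Big|\le e^{-c_*N}\|F\|_2\|F'\|_2 .
\]
\end{proposition}

\begin{proof}
Let $t_0=\lceil N/(10\chp)\rceil$. By Cauchy--Schwarz, it suffices to treat a pair of atoms of $\xi^s_{t_0}$ and $\xi^u_{t_0}$, with normalized measures. There $\Phi$ is within $e^{-N}$ of a Taylor polynomial in $\Pol\otimes\Pol$, where $\omega$ does not depend on $G$ or $r$. We replace $\Phi$ by this polynomial. For stable and unstable atoms $P$ and $Q$, put
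\[
s(P,Q)=\sup_{v,v'\in P,\ w,w'\in Q}|\Phi(v,w)-\Phi(v',w)-\Phi(v,w')+\Phi(v',w')|.
\]

\smallskip\noindent\textbf{Critical pairs of atoms.}
For $(v,w)\in S\times S'$ let $P_i=\xi^s_i(v)$ and $Q_j=\xi^u_j(w)$. Let $\tilde s(i,j)$ be the norm of $\Phi$, modulo functions of one variable, for the Lyapunov norms at $f^{-i}v$ and $f^jw$. Then $e^{N/4}\le\tilde s(t_0,t_0)\le e^{2N}$. Increasing $i$ or $j$ by one multiplies $\tilde s$ by a factor in $[e^{-C_0},e^{-\chm}]$. If $f^{-i}v$ and $f^jw$ lie in a Lusin set $K$, then $\tilde s(i,j)$ and $s(P_i,Q_j)$ agree up to a factor $C_K$.

Let $m=\lfloor N/(8C_0)\rfloor$. To each $j\in[t_0,t_0+m)$ assign the first $i\ge t_0$ with $\tilde s(i,j)\le1/C_K$. This assignment is at most $C$-to-one and has values at most $CN$, with $C$ independent of $K$. Fix $K$ of sufficiently large measure, and take $G$ with uniform frequencies of visits to $K$. Then there is $s_0>0$ such that at least $m/2$ of these $j$ satisfy $f^jw\in K$ and admit an $i$ with
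\begin{equation}\label{e.crit}
f^{-i}v\in K,\qquad s_0\le s(P_i,Q_j)\le1 .
\end{equation}
A given $i$ satisfies \eqref{e.crit} for only boundedly many such $j$.

\smallskip\noindent\textbf{A maximal function.}
Extend $F$ by zero. For a stable atom $P$ and a real $g\in\Pol$, let $H_P(g)$ be the mean of $Fe^{ig}$ on $P$. Consider the maximal function of Peetre type
\[
u_P(g)=\sup_{g'}\frac{|H_P(g+g')|}{1+\osc_Pg'} .
\]
If $v_0\in P$ and $\osc_Pg'\le1$, then
\begin{equation}\label{e.bern}
|H_P(g+g')-e^{ig'(v_0)}H_P(g)|\le C\,u_P(g)\osc_Pg' .
\end{equation}
This is Bernstein's inequality for $t\mapsto H_P\big(g+t(g'-g'(v_0))/\osc_Pg'\big)$. That function is entire of type at most one, and is bounded by $(1+|t|)u_P(g)$ on the real line.

Let $\mathbb E$ denote the mean over the atoms $P'\subset P$ of some finer level. Then $u_P^2\le\mathbb Eu_{P'}^2$, and $u_P^2$ is at most the mean of $|F|^2$ on $P$. Given $L$ and $\delta$, call $g$ \emph{aligned on $P$} if
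\[
u_P(g)^2>(1-\delta)\,\mathbb Eu_{P'}(g)^2
\]
for the atoms $P'$ lying $L$ levels below $P$.

\begin{claim}\label{c.align}
For every $\eta>0$ there are $L$ and $\delta$ with the following property. Let $P=P_i$ with $f^{-i}v\in K$. If $g_1,g_2$ are aligned on $P$ and $\osc_P(g_2-g_1)\le1$, then $\osc_P(g_2-g_1)\le\eta$.
\end{claim}

\begin{proof}
Given $\vartheta<1/2$, take $L$ so large that $\osc_{P'}\le\vartheta\osc_P$ on $\Pol$ for all $P'$. If $g$ is aligned, then
\[
|H_P(g+g')|\le(1+\vartheta\osc_Pg')(1-\delta)^{-1/2}u_P(g).
\]
So the supremum defining $u_P(g)$ is approached with $\osc_Pg'=O(\delta)$. By \eqref{e.bern}, $|H_P(g)|\ge(1-O(\delta))u_P(g)$. It follows that
\[
\mathbb E|H_{P'}(g)-H_P(g)|^2=O(\delta)\,u_P(g)^2 .
\]
Apply this to $g_1$ and $g_2$, noting that $u_P(g_2)\le2u_P(g_1)$, and apply \eqref{e.bern} on each $P'$. We obtain
\[
\big\|H_P(g_2)-e^{i(g_2-g_1)}H_P(g_1)\big\|_{L^2(P)}\le C(\vartheta+\sqrt\delta)\,|H_P(g_1)| .
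\]
Thus $g_2-g_1$ has standard deviation $O(\vartheta+\sqrt\delta)$ on $P$. On such atoms, standard deviation and oscillation are uniformly comparable on $\Pol$.
\end{proof}

\noindent\textbf{Counting the gains.}
Fix $v\in S$ and write $g_w=\Phi(\cdot,w)$. Let $Q\in\xi^u_j$ meet $f^{-j}K$ and admit an $i$ as in \eqref{e.crit}, and choose one such $i=i(Q)$. There are $v',v''\in P_i$ such that $g=\Phi(v',\cdot)-\Phi(v'',\cdot)$ has $\osc_Qg\ge s_0/2$.

By Claim~\ref{c.align}, $g$ varies by at most $\eta$ on the set of $w\in Q$ for which $g_w$ is aligned on $P_i$. For small $\eta$, Lemma~\ref{l.nc} covers this set by atoms, lying a bounded number of levels below $Q$, of total conditional measure at most $1/8$. Now apply Lemma~\ref{l.tree}. For all $w\in S'$ outside a set of measure $e^{-cN}$, the number $\nu(v,w)$ of levels $i\le CN$ at which $g_w$ is not aligned on $P_i$ is at least $cN$.

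Now fix $w$ and descend the tree of stable atoms. Move $L$ levels when $g_w$ is not aligned, and one level otherwise. This gives
\[
|H_{P_{t_0}}(g_w)|^2\le\int(1-\delta)^{\lfloor\nu(v,w)/L\rfloor}|F(v)|^2\,dv .
\]
Integrating over $w\in S'$ proves the proposition. The rate depends on $K$, but not on $G$.
\end{proof}

\section{Correction of center errors}\label{s.steer}

In this section we work in the lift $M''$ of Section~\ref{ss.curv}. The manifolds $\Sigma$ and the constants $\chm,\chp$ refer to this lift, and $\lambda$ ranges over the positive exponents of $M'$. Put $\kappa=\min(\chm,1)/20$.

\subsection{Levels of unstable discs}

For small $\eps$, take $\eps$-Lyapunov charts on $\Sigma$, with stable, center and unstable coordinates $(v,c,w)$. We take them so small that, along orbits staying in the charts, the bundles $E_\chi\subset TM'$ and $V^c/V_\lambda$ have growth rates $\chi$ and $0$, up to $\eps$. Let $W^{cs}(y)\subset\Sigma(y)$ be locally invariant $C^1$ center-stable manifolds.

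By Theorem~\ref{D}, the local stable and unstable manifolds inside $\Sigma$ are $Z^s$ and $Z^u$. The form $\theta$ vanishes on them, because it is invariant and its values grow subexponentially.

Fix a Lusin set $K$ as in Remark~\ref{r.plaque}, and an adapted partition $\cP$. We use the same coordinates at all points of a piece of $K$. An \emph{unstable disc at $y\in K$} is a $C^1$ graph of small slope in $\Sigma(y)$ over the $w$-ball of the chart.

\begin{definition}
An unstable disc $D$ at $y$ has \emph{level $n$} if $|\theta|\le e^{-(2\chp+1)n}$ on its unit tangent vectors, and some curve $\gamma\subset W^{cs}(y)$ from $y$ to $D$ satisfies
\[
\operatorname{length}(\gamma)\le e^{-4\kappa n},\qquad \int_\gamma|\theta_\lambda|\le e^{-(2\lambda+\kappa)n}\quad\text{for every }\lambda .
\]
\end{definition}

A disc of level $n$ has all smaller levels, and the local unstable manifold of $y$ has every level. Below, $C$ is independent of $\eps$ and $K$, and $n$ is large. The sign $\lesssim$ means inequality up to a factor $e^{C\eps n}$.

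\begin{lemma}\label{l.wait}
Let $D$ have level $n$ at $y\in K$.
\begin{enumerate}
\item Suppose that $f^ty\in K$ and $n'=n-C\eps t-C_K\ge n/2$. Then $f^tD$ contains a disc of level $n'$ at $f^ty$, whose points have stayed in the charts along the orbit of $y$.
\item Suppose that $y'\in K$ has the same plaque as $y$ and $d(y,y')\le Ce^{-4\kappa n}$. Then $D$ has level $c_0n$ at $y'$, where $c_0=\kappa/(\chp+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply the graph transform to $D$ and iterate $\gamma$. Its length and the integrals of $|\theta_\lambda|$ grow by at most $C_Ke^{C\eps t}$, while tangent vectors of $D$ are expanded. For (2), join $y'$ to $D$ inside $W^{cs}(y')$ by any curve of length $O(e^{-4\kappa n})$.
\end{proof}

The next statement raises the level. The functions $a$ and $b$ will be the values before and after the correction.

\begin{proposition}\label{p.steer}
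There is $\tau\in(0,1/4)$ such that, for every small $\eps$, there are Lusin sets $G\subset K$ with the following property for large $n$. Let $E\subset G\cap f^nG\cap f^{-n}G$ have measure at least $e^{-\eps n}$. Let $a<b$ be measurable functions on $E$ with finitely many values. For each $y\in E$, let $D(y)$ be any disc of level $n$ at $f^{-n}y$.

Then there are $y,y'\in E$ such that $a(y)<b(y')$ and $f^{2n}D(y)$ contains a disc of level $(1+\tau)n$ at $f^ny'$.
\end{proposition}

If $V^c=0$, take $y'=y$ and use the stable contraction. So assume that $d=\dim V^c>0$. Put
\[
c_1=\min(c_*,1)\,\kappa/4,\qquad \kappa'=c_1/(2d),\qquad \tau=\kappa'/(4\chp+4).
\]

\subsection{A local model}

Divide $K\cap f^nK\cap f^{-n}K$ into \emph{cells} according to the plaque, the name on $[-n,n]$, and the position in a grid of side $e^{-4\kappa n}$. Choose measurably a point $x$ in each cell. For $y$ in the cell, let $v(y)$ be the stable coordinate of $f^{-n}y$ and $w(y)$ the unstable coordinate of $f^ny$, in the charts along $x$.

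\begin{lemma}\label{l.model}
For each cell there are a holomorphic map $\Phi(v,w)$ into $\mathbb C^d$, defined on a polydisc of fixed size and real on real points, and vectors $z^s(y),z^u(y),z^u(D)\in\mathbb R^d$, with the following properties. Here $y,y'$ lie in the cell and $D$ has level $n$ at $f^{-n}y$.
\begin{enumerate}
\item The function $z^*$ is constant on atoms of $\xi^*_n$ inside the cell. Moreover
\[
|z^u(y)-z^s(y)-\Phi(v(y),w(y))|\le1,\qquad |z^u(D)-z^u(y)|\lesssim e^{\kappa'n}.
\]
\item We have $|\Phi|\lesssim e^{(\kappa+\kappa')n}$, and $\|\partial_v\partial_w(\zeta\cdot\Phi)\|\gtrsim|\zeta|e^{(\kappa+\kappa')n}$ everywhere, for all $\zeta\in\mathbb R^d$.
\item If $|z^u(D)-z^s(y')-\Phi(v(y),w(y'))|\le C$, then $f^{2n}D$ contains a disc of level $(1+\tau)n$ at $f^ny'$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Cross coordinates.}
Consider the complex orbit segments $(p_t)_{|t|\le n}$ in the charts along $x$. They are parametrized holomorphically by the stable coordinate $v$ of $p_{-n}$, the center coordinate $c$ of $p_0$, and the unstable coordinate $w$ of $p_n$. We let $v,w$ range over balls of fixed size, and $c$ over a ball of radius $e^{-C_1\eps n}$ with $C_1$ large. This box contains the cell.

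All first derivatives of the $p_t$ are $\lesssim1$. The derivatives $\partial_vp_t$ for $t\ge0$, and $\partial_wp_t$ for $t\le0$, are $\lesssim e^{-\chm n}$.

Pull back the forms at time $0$ to the box. Evaluate $\pi_\chi$ at time $n$ if $\chi>0$, and at time $-n$ if $\chi<0$. By invariance,
\begin{equation}\label{e.pi}
|\pi_\chi|\lesssim e^{-|\chi|n},\qquad |\pi_\chi(\partial_v)|+|\pi_{-\chi}(\partial_w)|\lesssim e^{-(\chi+\chm)n}\quad(\chi>0).
\end{equation}

Choose an analytic frame of $V^c$ adapted to the flag $(V_\lambda)$. It splits $\theta$ into blocks $\theta^\lambda$, some possibly empty, with $\theta_\lambda=(\theta^{\lambda'})_{\lambda'\ge\lambda}$. Normalize $c$ so that $\theta(\partial_c)$ is the identity at the origin. Put $\rho_\lambda=e^{-2\lambda n}$. Only exponents $\chi\ge\lambda$ contribute to the block $\Omega^\lambda$, so $|\Omega^\lambda|\lesssim\rho_\lambda$ on the whole box.

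\smallskip\noindent\textbf{Approximate first integrals.}
Fix $\lambda$, and call the coordinates $(c^{\lambda'})_{\lambda'\ge\lambda}$ vertical. Lift the other coordinate fields to $\ker\theta_\lambda$. By Proposition~\ref{p.curv}, the brackets of the lifted fields are vertical and $\lesssim\rho_\lambda$.

Follow the lifted radial lines back to the vertical axis. The vertical coordinates of the endpoint are functions on a slightly smaller box, whose derivatives along the lifted fields are $\lesssim\rho_\lambda$. Let $z^\lambda$ be their block of index $\lambda$. Doing this for every $\lambda$, we get $z=(z^\lambda)$ with
\begin{equation}\label{e.dz}
dz=\Xi\theta-\alpha,\qquad|\alpha^\lambda|\lesssim\rho_\lambda,\qquad \|\Xi^{\pm1}\|\lesssim1 .
\end{equation}
Here $\Xi$ is block triangular: $(\Xi\theta)^\lambda$ involves only $\theta_\lambda$.

Differentiating gives $d\alpha=\Xi\Omega$ on $\ker\theta$. The vectors $\partial_v$ and $\partial_w$ are within $\lesssim e^{-\chm n}$ of $\ker\theta$. So on pairs of these vectors,
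\begin{equation}\label{e.dalpha}
|d\alpha^\lambda-(\Xi\Omega)^\lambda|\lesssim e^{-\chm n}\rho_\lambda .
\end{equation}
By \eqref{e.pi}, $|d\alpha^\lambda|\lesssim e^{-\chm n}\rho_\lambda$ on pairs $(\partial_v,\partial_v)$ and $(\partial_w,\partial_w)$.

Let $I^u(v,w)$ and $I^s(v,w)$ be the integrals of $\alpha$ along the segments from $(v,0,0)$ and from $(0,0,w)$ to $(v,0,w)$. From now on, measure the blocks of index $\lambda$ of $z,I^u,I^s$ in the unit $\rho_\lambda e^{-(\kappa+\kappa')n}$. Put $\Phi=I^u-I^s$.

\smallskip\noindent\textbf{Proof of (1).}
In the box, $D$ is a graph over $w$ with slope $\lesssim e^{-\chm n}$, on which $|c|+|v-v(y)|\lesssim e^{-4\kappa n}$. By \eqref{e.dz}, the bound on $\theta|_D$, and the near closedness of $\alpha$ in $w$, the function $z+I^u$ varies on $D$ by $o(1)$ units. Let $z^u(D)$ be its value at $w=0$, and let $z^u(y)$ be this value for the local unstable manifold of $f^{-n}y$.

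Define $z^s(y)$ in the same way from $z+I^s$ on the stable manifold of $y$. The constancy on atoms is then clear, and evaluating both functions at $y$ gives the first inequality.

The curve $\gamma$ attached to $D$ stays in the box and has length $\lesssim e^{-4\kappa n}$ there. Integrating \eqref{e.dz} along it gives the second inequality.

\smallskip\noindent\textbf{Proof of (2).}
The upper bound follows from \eqref{e.dz}. By \eqref{e.dalpha}, up to exponentially smaller terms,
\[
\partial_v\partial_w\Phi^\lambda=e^{(\kappa+\kappa')n}\,\Xi^{\lambda\lambda}\beta^\lambda\big(e^{\lambda n}\pi_{-\lambda}\partial_v,\ e^{\lambda n}\pi_\lambda\partial_w\big).
\]
At time $n$ the vectors $\partial_w$ span a space close to $T^u$. Hence $(e^{\chi n}\pi_\chi)_{\chi>0}$ maps their span onto $\bigoplus_{\chi>0}\pi_\chi T\Sigma$, with a right inverse of norm $\lesssim1$. The same holds for $\partial_v$ and the negative exponents.

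By the definition of the flag, the values of $\beta^\lambda$ on $\pi_{-\lambda}T\Sigma\times\pi_\lambda T\Sigma$ span the block of index $\lambda$. Choose the largest block $\zeta^\lambda$ of $\zeta$, and test on vectors whose only nonzero components are $\pi_{\mp\lambda}$. This gives the lower bound.

\smallskip\noindent\textbf{Proof of (3).}
In the box, $W^{cs}(y')$ is a graph over $(v,c)$. Let $p$ be its intersection with $D$, and let $p'$ be the point of the stable manifold of $y'$ with the same coordinate $v$. The hypothesis says that $z(p)-z(p')$ is $O(1)$ units.

On the slice of $W^{cs}(y')$ with this value of $v$, the map $z$ is a coordinate system. Join $y'$ to $p'$ inside the stable manifold, where $\theta=0$. Then join $p'$ to $p$ by a segment in the coordinate $z$.

By \eqref{e.dz}, the integral of $|\theta_\lambda|$ along this curve is $\lesssim e^{-(2\lambda+\kappa+\kappa')n}$. This remains true at time $n$, when its length is $\lesssim e^{-\chm n}$. Meanwhile the bound on $\theta|_D$ improves by a factor $e^{-\chm n}$. The choice of $\tau$ gives level $(1+\tau)n$.
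\end{proof}

\subsection{End of the proof of Proposition~\ref{p.steer}}

For $y$ in a cell, let $P$ and $Q$ be its names on $[-2n,-n]$ and $[n,2n]$. Inside the cell, $P$ determines $v(y)$ up to $e^{-3\kappa n}$, as one sees in cross coordinates on $[-2n,n]$. In the same way $Q$ determines $w(y)$. We write $\Phi(P,Q)$ for the value of $\Phi$ at chosen representatives.

Let $k,l\in\mathbb Z^d$ be the integer parts of $z^u(y)$ and $z^s(y)$. Define the \emph{labels} $X=(P,k)$ and $Y=(Q,l)$. Let $m$ be the conditional measure on the cell.

By Remark~\ref{r.plaque} and Lemmas~\ref{l.info} and~\ref{l.model}(1), the cell together with $X$ has information $o(n)$ given $\xi^u_n$. The same holds for $Y$ and $\xi^s_n$. Using Lemma~\ref{l.info} again, choose $G$ so that at its points, for large $n$,
\begin{equation}\label{e.indep}
m(Q\mid X)\le e^{\eps n}m(Q),\qquad m(P\mid Y)\le e^{\eps n}m(P).
\end{equation}
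We also require that $m(P),m(Q)\ge e^{-(h+1)n}$, that the cell has conditional measure at least $e^{-\eps n}$ in the atoms of $\xi^s_n$ and $\xi^u_n$, and that Proposition~\ref{p.osc} holds on $G$. In particular, at most $e^{Cn}$ labels occur in $G$ in one cell.

\smallskip\noindent\textbf{The main term.}
Choose a cell with $m(E)\ge e^{-\eps n}$, and let $m^-$ and $m^+$ be the laws of $P$ and $Q$ under $m|_E$. Remove from $E$ the points with $m^-(P)<e^{-2\eps n}m(P)$ or $m^+(Q)<e^{-2\eps n}m(Q)$. The remaining set $E'$ has $m(E')\ge e^{-\eps n}/2$.

Put $F(X)=m(X\mid P)^{1/2}$ and $F'(Y)=m(Y\mid Q)^{1/2}$. Then
\begin{equation}\label{e.norms}
\sum_Xm^-(P)F(X)^2\le1,\qquad\sum_Ym^+(Q)F'(Y)^2\le1 .
\end{equation}
For a pair of labels occurring in $E'$, the geometric mean of the two bounds in \eqref{e.indep} gives
\[
m(X,Y)\le e^{5\eps n}m^-(P)m^+(Q)F(X)F'(Y).
\]

For each label $X$ choose $y_X\in E'$ with that label and minimal $a$. For each $Y$ choose $y_Y\in E'$ with that label and maximal $b$. Every pair occurring in $E'$ satisfies $a(y_X)<b(y_Y)$.

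Rank these values and split the ranks dyadically. The relation $a(y_X)<b(y_Y)$ becomes a union of $O(n)$ families of rectangles $A_j\times B_j$. Within one family, the $A_j$ are disjoint and the $B_j$ are disjoint. Fix a family that carries a proportion at least $1/(Cn)$ of $E'$.

Let $\varphi\ge0$ be a smooth compactly supported function on $\mathbb R^d$ which is at least one on a large fixed ball. For vectors $o=(o_X)$ put
\[
S(o)=\sum_j\sum_{(X,Y)\in A_j\times B_j}m^-(P)m^+(Q)F(X)F'(Y)\,\varphi\big(k+o_X-l-\Phi(P,Q)\big).
\]
By Lemma~\ref{l.model}(1), $S(0)\ge e^{-7\eps n}$.

Now take $o_X=z^u(D(y_X))-k$, so that $|o_X|\lesssim e^{\kappa'n}$. It suffices to prove that $S(o)>0$. A nonzero term then gives points $y=y_X$ and $y'=y_Y$ as required, by Lemma~\ref{l.model}(3).

\smallskip\noindent\textbf{The error term.}
Apply Fourier inversion to $\varphi$. At frequency $\zeta$, the $j$th term is the bilinear form with kernel $e^{-i\zeta\cdot\Phi(P,Q)}$ on $L^2(m^-)\times L^2(m^+)$, evaluated on the sums
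\[
\sum_{k\colon(P,k)\in A_j}F(X)e^{i\zeta\cdot(k+o_X)},\qquad\sum_{l\colon(Q,l)\in B_j}F'(Y)e^{-i\zeta\cdot l}.
\]
For fixed $P$, a unit ball contains $\lesssim e^{d\kappa'n}$ of the points $k+o_X$. So the first sum has squared norm $\lesssim e^{d\kappa'n}\sum_kF(X)^2$ in $L^2(|\hat\varphi|\,d\zeta)$. The second has squared norm $O(\sum_lF'(Y)^2)$.

Frequencies $|\zeta|>e^{\kappa n/2}$ are negligible, by the rapid decay of $\hat\varphi$.

Let $e^{-\kappa n/2}\le|\zeta|\le e^{\kappa n/2}$. We claim that the bilinear form has norm $\lesssim e^{-c_1n}$. Up to an error $e^{-\kappa n}$, it is a restriction of the form with kernel $e^{-i\zeta\cdot\Phi(v(y),w(y'))}$ on $L^2(m|_E)\times L^2(m|_E)$. Disintegrate $y$ along $\xi^s_n$ and $y'$ along $\xi^u_n$. The resulting measures have density at most $e^{\eps n}$ with respect to the conditional measures of $\mu$. By Lemma~\ref{l.model}(2), Proposition~\ref{p.osc} applies at the points $f^{-n}y$ and $f^ny'$ with some $N\ge\kappa n/2$. Here we use that $v$ and $w$ are coordinates on $Z^s$ and $Z^u$. This proves the claim.

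For $|\zeta|<e^{-\kappa n/2}$, expand $e^{i\zeta\cdot o_X}$ in a power series. The first sum then differs from its value at $o=0$ by $\lesssim e^{(\kappa'-\kappa/2)n}(\sum_kF(X)^2)^{1/2}$ in $L^2$ of this range. The bilinear form has norm at most one.

Summing over $j$ with Cauchy--Schwarz and \eqref{e.norms}, we find
\[
|S(o)-S(0)|\lesssim e^{(d\kappa'-c_1)n}+e^{(\kappa'-\kappa/2)n}\lesssim e^{-c_1n/2}.
\]
For small $\eps$ this is less than $S(0)$. \qed

\section{Proof of Theorems~\ref{A} and~\ref{B}}\label{s.end}

Both theorems follow from the next statement. Distances between measures refer to a Wasserstein metric.

\begin{proposition}\label{p.lower}
Let $0<\sigma<h$. There are ergodic measures arbitrarily close to $\mu$ whose entropy is arbitrarily close to $(h+\sigma)/2$.
\end{proposition}

\subsection{Proof of Proposition~\ref{p.lower}}

Discs and plaques lie in $M''$, while Bowen balls and separation refer to the original manifold $M$.

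\smallskip\noindent\textbf{The constants.}
Fix a small $\eta>0$. Choose $r\in(0,\eta)$ with two properties. First, typical Bowen balls of radius $4r$ and large length $T$ have measure at most $e^{-(h-\eta)T}$ \cite{BK}. Second, every Bowen ball of radius $4r$ and length $T$ is covered by $e^{\eta T+o(T)}$ Bowen balls of any fixed smaller radius. This is possible since smooth maps are asymptotically entropy expansive \cite{Buz,Bow}.

Next choose, in this order, a large $A$, small numbers $\gamma\ll\min(\eta,\sigma)$ and $\delta$, a large integer $L$, and a small $\eps<\gamma$. Take charts of size less than $r$, sets $G\subset K$ as in Section~\ref{s.steer} with $\mu(G)>1-\delta$, and $\cP$ of diameter less than $r$. Finally let $n$ be large, and put $T=Ln$ and $n_0=c_0^2n/4$.

\smallskip\noindent\textbf{The allowed pairs of words.}
Let $\cN$ be the set of $\cP$-words of length $T$ whose measure lies between $e^{-(h\pm\eps)T}$ and which are represented by an orbit segment with empirical measure $\eta$-close to $\mu$. Fix such representatives.

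Choose $R\subset\cN\times\cN$ at random, including each pair with probability $e^{\sigma T}/|\cN|$. By Chernoff's bound and a union bound over pairs of subsets, we can fix $R$ so that $|R|\le2e^{\sigma T}|\cN|$, and so that any two subsets of density at least $e^{-\sigma T/10}$ span at least half the expected number of pairs.

In this section a \emph{cell} consists of the points of $K$ with a given plaque and a given position in a grid of side $e^{-4\kappa n}$. Let $P(y)$ and $Q(y)$ be the words of $y$ on $[-T,0)$ and $[0,T)$. By Lemma~\ref{l.info} we may assume that, for $y\in G$, both words lie in $\cN$ and have conditional measure at most $e^{-(h-\gamma)T}$ in the cell. Call $y$ \emph{good} if $y,f^Ty\in G$.

\begin{claim}\label{c.switch}
Let $(R',\sigma')$ be $(R,\sigma)$ or $(\cN\times\cN,h)$, and let $W$ be measurable with values in $[-\infty,\infty)$. Every $y$ outside a set of measure $C\delta$ is good and has the following property. Its cell contains at least $e^{(\sigma'-3\gamma)T}$ good points $y'$, with distinct words $Q(y')$, such that $(P(y),Q(y'))\in R'$ and $W(y')\ge W(y)$.
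\end{claim}

\begin{proof}
Discard the cells in which the good points have conditional measure less than $2\delta$. In any other cell, choose a set $B$ of good points, of conditional measure between $\delta$ and $2\delta$, on which $W$ is at least as large as at the other good points. Discard $y\in B$.

The points of $B$ have at least $\delta e^{(h-\gamma)T}$ different words $Q$. This settles the case $R'=\cN\times\cN$.

For $R'=R$, the words $P$ with fewer than half the expected number of neighbors among these words have density less than $e^{-\sigma T/10}$. The good points with such a word $P$ have conditional measure at most $e^{(2\gamma-\sigma/10)T}$, and we discard them too.
\end{proof}

A Bowen ball of radius $3r$ and length $T$ about a good point meets at most $e^{(\eta+\eps)T}$ words of $\cN$. So we can keep $e^{(\sigma'-2\eta)T}$ of the points $y'$ in the claim, pairwise $(T,3r)$-separated.

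\smallskip\noindent\textbf{The value function.}
A \emph{marking} of an orbit segment is a family of disjoint time intervals of length $2T$. On each of them, the orbit must follow within distance $2r$ the representative of $P$ and then that of $Q$, for some $(P,Q)\in R$.

Fix a horizon $H$. For $t\le H$, let $u_t(z)$ be the least number of unmarked times in a marking of the first $H-t$ iterates of $z$. For $y\in K$ define
\[
\Gamma_t(y,k)=\min_D\ \max_{Z\subset D}\ \log\sum_{z\in Z}e^{-Au_t(z)},
\]
where $D$ runs over the discs of level $k$ at $y$, and $Z$ over $(H-t,r)$-separated sets. This function takes finitely many values, is nondecreasing in $k$, and is at least $-A(H-t)$. It is measurable, since its sublevel sets are projections of Borel sets.

We have three inequalities, valid as long as the times involved do not exceed $H$. First, under the conditions of Lemma~\ref{l.wait}(1),
\begin{equation}\label{e.wait}
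\Gamma_t(y,k)\ge\Gamma_{t+s}(f^sy,\ k-C\eps s-C_K)-As .
\end{equation}

Second, for $k\ge n_0/2$ there is a set $E_{t,k}$ of measure less than $e^{-\eps k}$ such that, if $y,f^ky,f^{2k}y\in G$ and $y\notin E_{t,k}$, then
\begin{equation}\label{e.steer}
\Gamma_t(y,k)\ge\Gamma_{t+2k}(f^{2k}y,\ (1+\tau)k)-2Ak .
\end{equation}
Otherwise apply Proposition~\ref{p.steer} to the image under $f^k$ of the set where \eqref{e.steer} fails. Take for $a$ and $b$ the two sides of \eqref{e.steer}, and take minimizing discs. We get $y,y'$ with $a(y)<b(y')$, whereas the inclusion of discs gives $a(y)\ge b(y')$.

Third, for $y$ outside a set of measure $C\delta$, the points $y$ and $f^{2T}y$ lie in $G$ and
\begin{equation}\label{e.block}
\Gamma_t(y,n)\ge\Gamma_{t+2T}(f^{2T}y,n_0)+(h+\sigma-4\eta)T .
\end{equation}
To prove this, apply Claim~\ref{c.switch} with $R'=R$ to $W_2(y)=\Gamma_{t+2T}(f^Ty,n_0)$. Then apply it with $R'=\cN\times\cN$ to the function $W_1$ which equals $W_2(f^Ty)$ when $f^Ty$ is not exceptional for the first application, and $-\infty$ otherwise.

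For most $y$ we obtain $e^{(h-2\eta)T}$ separated points $y'$ in its cell. For each of them we obtain $e^{(\sigma-2\eta)T}$ separated points $y''$ in the cell of $f^Ty'$, with
\[
(Q(y'),Q(y''))\in R,\qquad W_2(y'')\ge W_2(f^Ty')\ge W_2(f^Ty).
\]
By Lemma~\ref{l.wait}, any disc of level $n$ at $y$ has a part that follows $y'$ for $T$ steps, then follows $y''$ for $T$ steps, and arrives at $f^Ty''$ with level $n_0$. These $2T$ steps can be marked, and different parts are $r$-separated. This gives \eqref{e.block}.

\smallskip\noindent\textbf{Restoring the level.}
We now chain these inequalities along the orbit of a single point $y$. Start at time $t_0=t+2T$ with level $n_0$. Given $t_j$ and $n_j$, put $k=\lfloor(1-\tau/2)n_j\rfloor$. Look for $s\le n_j$ such that the orbit is in $G$ at the times $t_j+s$, $t_j+s+k$ and $t_j+s+2k$. Apply \eqref{e.wait} and then \eqref{e.steer}, and put
\[
t_{j+1}=t_j+s+2k,\qquad n_{j+1}=(1+\tau)k\ge(1+\tau/4)n_j .
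\]
Then $t_{j+1}-t_0\le C_\tau n_j$, where $C_\tau$ depends only on $\tau$.

Call $t$ a \emph{start} for $y$ if:
\begin{itemize}
\item \eqref{e.block} holds at $f^ty$;
\item in every interval $[t_0,t_0+\ell]$, the orbit is outside $G$ with frequency less than $1/(10C_\tau)$;
\item $f^{t'}y\notin E_{t',k}$ for all $k\ge n_0/2$ and $t'\in[t_0,t_0+2C_\tau k]$.
\end{itemize}
From a start, the recursion continues up to the horizon. By the maximal ergodic inequality and the smallness of $\sum_{k\ge n_0/2}ke^{-\eps k}$, each $t\le H-2T$ is a start with probability at least $1-C\delta$. This bound does not depend on $H$.

Let $t$ be a start, and let $t'\ge t_0+2C_\tau n$ satisfy $f^{t'}y\in G$. If $t_j\le t'<t_{j+1}$, then $n_j\ge2n$ and $t'-t_j\le3n_j$. One more use of \eqref{e.wait} gives
\[
\Gamma_t(f^ty,n)\ge\Gamma_{t'}(f^{t'}y,n)+(h+\sigma-4\eta)T-A(t'-t-2T).
\]

Choose $y$ for which all but $C\delta H+2T$ times in $[0,H]$ are starts. Apply this inequality repeatedly, passing each time to the first admissible start. The time not covered by the blocks of length $2T$ is at most $C(\delta+1/L)H+O(T)$. Since $\delta$ and $1/L$ were chosen after $A$, at the first start $t$ we obtain, for large $H$,
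\begin{equation}\label{e.pressure}
\Gamma_t(f^ty,n)\ge\Big(\frac{h+\sigma}2-3\eta\Big)H .
\end{equation}

\smallskip\noindent\textbf{The ergodic measure.}
Bi-infinite orbits in $M$, together with their markings, form a compact invariant subset of $M\times\{0,1\}^{\mathbb Z}$. The function equal to $-A$ at unmarked times, and to $0$ at marked times, is continuous on it. By \eqref{e.pressure}, its pressure is at least $(h+\sigma)/2-3\eta$.

The variational principle gives an ergodic measure $\tilde\nu$, with frequency $u$ of unmarked times, such that
\[
h(\tilde\nu)-Au\ge\frac{h+\sigma}2-4\eta .
\]
The markings have entropy $O(T^{-1}\log T)$. So the projection $\nu$ of $\tilde\nu$ to $M$ is ergodic and satisfies $h(\nu)\ge(h+\sigma)/2-5\eta$. Moreover $u\le(\htop(f)+1)/A$. For large $A$, it follows that $\nu$ is $C\eta$-close to $\mu$.

For the upper bound, cover $M$ by $N_r$ balls of radius $r$. A typical orbit segment of length $H$ is determined up to distance $4r$ by its marking, a pair in $R$ for each marked interval, and a ball for each unmarked time. By Katok's entropy formula \cite{Kat} and the choice of $r$,
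\[
h(\nu)\le\frac{\log|R|}{2T}+u\log N_r+\eta+O\Big(\frac{\log T}T\Big)\le\frac{h+\sigma}2+3\eta .
\]
Since $\eta$ is arbitrary, the proposition follows. \qed

\subsection{End of the proof of Theorems~\ref{A} and~\ref{B}}

We conclude with a Baire argument, as in \cite{Sun25}. Fix $0\le h_0<h(\mu)$, and let $\mathcal X$ be the closure of the set of ergodic measures of entropy greater than $h_0$. The ergodic measures form a dense $G_\delta$ subset of $\mathcal X$.

Entropy is upper semicontinuous for smooth maps \cite{New}. So every measure in $\mathcal X$ has entropy at least $h_0$, and the sets
\[
\mathcal U_k=\{\nu\in\mathcal X\colon h(\nu)<h_0+1/k\}
\]
are open in $\mathcal X$.

Proposition~\ref{p.lower} multiplies the entropy of an ergodic measure by nearly any prescribed factor in $(1/2,1)$, while moving the measure arbitrarily little. Applying it finitely many times shows that each $\mathcal U_k$ is dense. A generic element of $\mathcal X$ is therefore ergodic and has entropy exactly $h_0$. Since $\mu\in\mathcal X$, this proves Theorem~\ref{B}.

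By upper semicontinuity, $f$ has an ergodic measure of entropy $\htop(f)$. Applying Theorem~\ref{B} to it proves Theorem~\ref{A}, and Corollary~\ref{C} follows. \qed

\end{document}
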